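# The diameter of totally unimodular polyhedra is quadratic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every pointed polyhedron in $\mathbb R^d$ with a totally unimodular constraint matrix has graph diameter at most $7d^2$. The best previous bound was $O(d^3\log d)$, and the order $d^2$ is optimal. More generally, the diameter is at most $7\kappa d^2$, where $\kappa$ is the largest absolute entry of a feasible simplex tableau. This is sharp up to an absolute constant for all $\kappa\ge1$ and $d\ge2$. We also give a randomized pivot rule that uses only improving pivots and reaches an optimum in $O(\kappa d^3\log(2\kappa d))$ expected steps. One estimate in the proofs resembles the Floater–Gillette–Sukumar gradient bound for Wachspress coordinates.

## 1. Introduction

Let $P=\{x\in\mathbb R^d:Ax\le b\}$ be nonempty, where $A$ has rank $d$ and rows $a_1,\dots,a_m$. Write $\operatorname{diam}P$ for the diameter of its vertex-edge graph.

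A disproof of the polynomial Hirsch conjecture has recently been reported (see [6]). Polynomial bounds do hold when the subdeterminants of $A$ are bounded, but their correct order has remained open, even for totally unimodular (TU) matrices.

### Previous results

- Dyer and Frieze [8] proved the first polynomial bound for TU matrices.
- Bonifas, Di Summa, Eisenbrand, Hähnle and Niemeier [3] improved it to $O(d^4\log d)$, and to $O(d^{3.5}\log d)$ for bounded $P$.
- Dadush and Hähnle [7] obtained $O(d^3\log d)$. More generally, they proved the bound $(8d/\tau)(1+\ln(1/\tau))$ for *$\tau$-wide* polyhedra. These are the polyhedra in which every vertex normal cone contains a Euclidean ball of radius $\tau$ centred on the unit sphere.
- Bludov et al. [2] proved $O(d^3\Delta\log(d\Delta))$ for integer matrices whose $d\times d$ minors are at most $\Delta$ in absolute value. They left the logarithm and the dependence on $d$ unsettled.

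In the other direction, Balinski [1] showed that the largest diameter of a $p\times q$ dual transportation polyhedron is exactly $(p-1)(q-1)$; see also [4]. These are TU polyhedra of dimension $p+q-1$, so the TU diameter can be as large as $\lfloor(d-1)^2/4\rfloor$.

### New results

A *feasible basis* is a set $B$ of $d$ independent rows with $A_B^{-1}b_B\in P$. Define
$$\kappa=\max_{B\text{ feasible}}\ \max_{j,i}\ \bigl|(AA_B^{-1})_{ji}\bigr|\ \ge 1 .$$
Thus every row is a combination of the rows of any feasible basis, with coefficients in $[-\kappa,\kappa]$. By Cramer's rule, $\kappa\le\Delta$ for integer $A$, and $\kappa=1$ for TU matrices.

**Theorem 1.** $\operatorname{diam}P\le 7\kappa d^2$. In particular, $\operatorname{diam}P\le7\Delta d^2$ for integer $A$, and $\operatorname{diam}P\le 7d^2$ for TU $A$.

Together with Balinski's examples, this shows that **the largest diameter of a $d$-dimensional TU polyhedron is $\Theta(d^2)$**.

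Theorem 1 follows from a statement valid for every norm. In the Euclidean case it gives $7d/\tau$ for $\tau$-wide polyhedra, which removes the logarithm from [7].

**Theorem 2.** Let $\|\cdot\|$ be a norm on $\mathbb R^d$ with unit ball $K$. Suppose the normal cone of each vertex $v$ contains a translate $R_v+K$ with $\|R_v\|\le L$. Then $\operatorname{diam}P\le 7dL$.

The simplex method needs paths along which the objective increases. Polynomial bounds for such paths are known for network flows [15], and there are general bounds that depend on $b$ [14]. The algorithms of [5, 7, 8, 10] work with auxiliary or perturbed objectives. I know of no earlier stated polynomial bound for increasing paths that covers all TU matrices, right-hand sides and objectives.

**Theorem 3.** Suppose $\langle c,x\rangle$ is bounded above on $P$. From every vertex there is a strictly $c$-increasing edge path to an optimal vertex, of length at most
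$$2\kappa d^3\ln(4\kappa d).$$
An explicit randomized pivot rule attains this bound in expectation. If $A$ is TU and $c\neq0$ is integral, there is also such a path of length $O(d^2\log(2d\|c\|_1))$.

Finally, Theorem 1 is sharp in both parameters simultaneously.

**Theorem 4.** For all $d\ge2$ and $\kappa_0\ge1$ there is a simple bounded $d$-polytope with $\kappa\le\kappa_0$ and diameter at least $\kappa_0d^2/14$.

### The idea and related work

Let $P$ be a simple polytope and $x$ an interior point. Let $p_f$ be the outer unit normal of facet $f$, divided by the distance from $x$ to the hyperplane of $f$. The Wachspress coordinate $\phi_v(x)$ is the fraction of the volume of $\operatorname{conv}\{p_f\}$ that lies in the normal cone of $v$ [13].

Floater, Gillette and Sukumar [12] observed that the logarithmic gradient of the unnormalized volume is $\sum_{f\ni v}p_f$. They estimated one term for each incident facet, and used the fact that there are only $d$ such facets, to obtain
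$$\sum_v|\nabla\phi_v|\le 2d/h_* .$$
Here $h_*$ is the least distance from a vertex to a non-incident facet hyperplane. The numbers of vertices and facets do not appear.

Our flux estimate has a similar form. We measure normal cones by the convex hull of the normals, $K=\operatorname{conv}\{\pm a_j\}$. We then control the flux through the boundary of each cone by the sum of its $d$ generators. The parameter $\kappa$ is analogous to $1/h_*$: for a simple polytope with unit normals and Euclidean diameter $1$, one has $\kappa\le1/h_*$.

Volume growth in the normal fan comes from [3]. Random segments, and the use of an inscribed ball to bound the surface of a cone, come from [7]. The facet-fixing step in Section 4 follows [7, 10]. The new ingredients are:

1. The choice of $K$, which saves a factor $d$.
2. Stopping the volume growth at a set of small perimeter and only then using a random segment, which removes the logarithm.
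3. A weighted flow towards $c$, which gives increasing paths.

## 2. The flux estimate

We may assume that $d\ge2$ and that $P$ has at least two vertices, since the other cases are trivial.

Let $C_v$ be the normal cone of the vertex $v$. These cones are $d$-dimensional, have disjoint interiors, and cover the convex cone $\Sigma=\operatorname{cone}\{a_j\}$. A facet of $C_v$ either lies in $\partial\Sigma$ or equals $C_v\cap C_u$ for a neighbour $u$ of $v$. In the latter case we call it a *wall*. The outer normal of $C_v$ on that wall is a positive multiple of $u-v$.

**Theorem 2 implies Theorem 1.** Choose a feasible basis $B_v$ at each vertex, and put
$$K=\operatorname{conv}\{\pm a_1,\dots,\pm a_m\},\qquad R_v=\kappa\sum_{i\in B_v}a_i,\qquad L=\kappa d. \tag{1}$$
Each vector $R_v\pm a_j$ has nonnegative coordinates in the basis $B_v$. Hence $R_v+K\subseteq C_v$. Since $\|a_i\|\le1$, we also have $\|R_v\|\le L$. ∎

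Now assume the hypothesis of Theorem 2. Then $L\ge1$, because otherwise $0$ would be interior to $C_v$ and $v$ would be the only vertex.

We will prove Theorem 2 with the constant $4+4\ln2<7$. By approximating $K$ from inside, we may therefore assume that $K$ is a polytope.

We use the following notation.

- $|S|$ is volume, $\mathcal H$ is $(d-1)$-dimensional area, and $n$ denotes an outer Euclidean unit normal.
- $\|n\|_*=\max_{y\in K}\langle n,y\rangle$. On facets of normal cones we use the measure $d\sigma=\|n\|_*\,d\mathcal H$.
- $\Omega=K\cap\Sigma$ and $h(n)=\max_{y\in\Omega}\langle n,y\rangle$. Thus $0\le h(n)\le\|n\|_*$, and $h$ vanishes on outer normals of $\Sigma$.

A *region* is a nonempty finite union of $d$-dimensional polytopes. Its perimeter is
$$\operatorname{Per}(S)=\int_{\partial S}h(n)\,d\mathcal H .$$

We use Wulff's anisotropic isoperimetric inequality (see, for example, [11]): for a convex body $\Omega$ with support function $h$, every region $S$ satisfies
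$$\operatorname{Per}(S)\ge d\,|S|^{1-1/d}|\Omega|^{1/d}. \tag{2}$$
It is usually stated with $0\in\operatorname{int}\Omega$. Translating $\Omega$ changes neither side, because $\int_{\partial S}n\,d\mathcal H=0$.

Decomposing $K\cap C_v$ into pyramids with apex $0$ gives
$$\int_{\partial K\cap C_v}\|n\|_*\,d\mathcal H=d\,|K\cap C_v|. \tag{3}$$
Also, $K\cap C_v$ contains $(R_v+K)/(L+1)$, so
$$|K\cap C_v|\ge(L+1)^{-d}|K|. \tag{4}$$

**Lemma 5.**

(a) For every region $S$, $\displaystyle\sum_{\text{walls }W}\sigma(W\cap\operatorname{int}S)\le\frac L2\operatorname{Per}(S)$.

(b) For every vertex $v$, $\sigma(\partial C_v\cap K)\le dL\,|K\cap C_v|$.

(c) If $c\notin C_v$, then
$$\int_{\partial C_v}\|y-c\|^{1-2d}\,d\sigma\le 2dL\int_{C_v}\|y-c\|^{-2d}\,dy .$$

*Proof.* If $n$ is the outer normal of a facet of $C_v$, then $\langle n,R_v+y\rangle\le0$ for all $y\in K$. Hence
$$\|n\|_*\le-\langle n,R_v\rangle. \tag{5}$$

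Apply the divergence theorem to the constant field $R_v$ on $\operatorname{int}S\cap\operatorname{int}C_v$. Up to null sets, the boundary of this set consists of $\partial S\cap\operatorname{int}C_v$ and a part of $\partial C_v$ that contains $\partial C_v\cap\operatorname{int}S$. By (5), and because $R_v/L\in\Omega$,
$$\sigma(\partial C_v\cap\operatorname{int}S)\le\int_{\partial S\cap\operatorname{int}C_v}\langle n,R_v\rangle\,d\mathcal H\le L\int_{\partial S\cap\operatorname{int}C_v}h(n)\,d\mathcal H .$$
Summing over $v$ counts each wall twice, which gives (a). Taking $S=K$ and using (3) gives (b).

For (c), put $\rho(y)=\|y-c\|^{1-2d}$ and apply the divergence theorem to the Lipschitz field $\rho R_v$ on $C_v$. Its flux through a sphere of large radius $r$ is $O(r^{-d})$, so there is no contribution from infinity. By (5),
$$\int_{\partial C_v}\rho\,d\sigma\le-\int_{C_v}\langle\nabla\rho,R_v\rangle\,dy .$$
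Almost everywhere, $|\langle\nabla\rho,R_v\rangle|\le(2d-1)\|R_v\|\,\|y-c\|^{-2d}$. This proves (c). ∎

## 3. Proof of Theorem 2

Fix a vertex $v$. Let $S_j$ be the union of the sets $K\cap C_u$ over all vertices $u$ at graph distance at most $j$ from $v$.

**Lemma 6.** There is an index $j\le2dL$ with $\operatorname{Per}(S_j)\le2d\,|S_j|$.

*Proof.* Up to null sets, $\partial S_j$ has three parts.

- The part in $\partial\Sigma$ contributes $0$ to the perimeter.
- The part in $\partial K$ contributes at most $d|S_j|$, by (3).
- The rest lies in walls of cones $C_u$ with $u$ at distance exactly $j+1$. By Lemma 5(b), it contributes at most $dL(|S_{j+1}|-|S_j|)$.

With $p_j=\operatorname{Per}(S_j)/(d|S_j|)$, this gives
$$\frac{|S_{j+1}|}{|S_j|}\ge1+\frac{p_j-1}{L}. \tag{6}$$

Put $r_j=(|S_j|/|\Omega|)^{1/d}$. By (2), $p_j\ge1/r_j$. By (4), $1/(L+1)\le r_j\le1$. Thus $x=(1-r_j)/(Lr_j)$ lies in $[0,1]$, where $1+x\ge2^x$. So (6) yields
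$$r_{j+1}\ge r_j2^{x/d}\ge r_j+\frac{\ln2}{dL}(1-r_j).$$
It follows that $1-r_{j+1}\le2^{-1/(dL)}(1-r_j)$. Also $1-r_0\le(1+1/L)^{-1}\le2^{-1/L}$. Hence
$$1-r_j\le2^{-(j+d)/(dL)}.$$
For $j_0=\lfloor dL\rfloor$ we obtain $r_{j_0}\ge1/2$, that is, $|S_{j_0}|\ge2^{-d}|\Omega|$.

Whenever $p_j>2$, inequality (6) gives $|S_{j+1}|\ge2^{1/L}|S_j|$. The volume never exceeds $|\Omega|$, so this happens for at most $dL$ indices $j\ge j_0$. Therefore some $j\le2dL$ has $p_j\le2$. ∎

**Lemma 7.** Let $S\subseteq\Omega$ be a region, let $z\in\Omega$, and let $X$ be uniformly distributed in $S$. The expected number of walls met by the segment $[X,(X+z)/2]$ is at most
$$(\ln 2)\,L\,\frac{\operatorname{Per}(S)}{|S|}.$$

*Proof.* Fix a wall $W$ with unit normal $n$. The segment $[x,(x+z)/2]$ meets $W$ exactly when $x$ lies in the image of the map
$$W\times[0,\tfrac12]\ni(y,t)\longmapsto x=\frac{y-tz}{1-t}.$$
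The Jacobian of this map is $(1-t)^{-d}|\langle n,x-z\rangle|$. For $x\in S$ it is at most $2(1-t)^{-d}\|n\|_*$, since $x,z\in K$.

Moreover, $x\in\operatorname{int}S$ if and only if $y\in\operatorname{int}S^t$, where $S^t=(1-t)S+tz$. So the probability of meeting $W$ is at most
$$\frac2{|S|}\int_0^{1/2}(1-t)^{-d}\,\sigma(W\cap\operatorname{int}S^t)\,dt .$$
Sum over $W$, apply Lemma 5(a), and use $\operatorname{Per}(S^t)=(1-t)^{d-1}\operatorname{Per}(S)$. The expectation is at most
$$\frac{L\operatorname{Per}(S)}{|S|}\int_0^{1/2}\frac{dt}{1-t},$$
which is the claimed bound. ∎

Now let $v,v'$ be two vertices, and let $S,S'$ be the regions that Lemma 6 provides for them. Choose $X\in S$ and $X'\in S'$ uniformly and independently. Apply Lemma 7 to each half of $[X,X']$, conditioning on the opposite endpoint. The whole segment meets at most $4(\ln2)dL$ walls in expectation.

Almost surely, the segment lies in $\operatorname{int}\Sigma$ and avoids all faces of the fan of dimension at most $d-2$, and its endpoints are interior to cones $C_u$ and $C_{u'}$. The walls it crosses then describe an edge path from $u$ to $u'$. For some outcome this path has length at most $4(\ln2)dL$.

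By the choice of $S$ and $S'$, the vertices $u$ and $u'$ are within distance $2dL$ of $v$ and $v'$ respectively. Hence
$$\operatorname{dist}(v,v')\le(4+4\ln2)\,dL<7dL .$$
This proves Theorems 2 and 1. ∎

## 4. Proof of Theorem 3

The argument works with any upper bound in place of $\kappa$.

### 4.1 Removing degeneracy

Choose a feasible basis at the starting vertex and number its rows last. Replace $b$ by $b+(\eta,\eta^2,\dots,\eta^m)$ for sufficiently small $\eta>0$. This standard perturbation has three properties:

- The starting basis remains feasible.
- Exactly $d$ rows are tight at each vertex.
- Every feasible basis of the new system is feasible for the old one. In particular, $\kappa$ does not increase.

As $\eta\to0$, an improving edge keeps its direction and tends either to an improving edge of $P$ or to a vertex. An optimal basis remains optimal. So it suffices to treat systems in which each vertex $v$ has exactly $d$ tight rows, forming a basis $B_v$.

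Use $K$ and $L=\kappa d$ from (1). Since the objective is bounded above, $c\in\Sigma$. If $c=0$ there is nothing to prove, so normalize $\|c\|=1$.

### 4.2 The pivot rule

For an improving edge $v\to u$, let $n$ be the Euclidean unit vector in direction $u-v$, and define
$$F_{vu}=\langle c,n\rangle\int_{C_v\cap C_u}\|y-c\|^{-2d}\,d\mathcal H(y).$$
This is positive. It is finite because $c$ is not in the hyperplane of the wall.

> **Rule.** At $v$, choose an improving edge $v\to u$ with probability proportional to $F_{vu}$.

Given $\varepsilon>0$, call $v$ *far* if $\|y-c\|\ge\varepsilon$ for all $y\in C_v$, and *near* otherwise. Optimal vertices are near.

**Lemma 8.** From any starting vertex, the number $T$ of steps until the rule reaches a near vertex satisfies
$$\Pr(T>j)\le He^{-j/L},\qquad\text{where } H=2L\left(\frac{4(L+1)}{\varepsilon}\right)^{d}.$$

*Proof.* For a far vertex $v$, put
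$$M_v=\int_{C_v}\|y-c\|^{-2d}\,dy,\qquad O_v=\sum_{u:\,v\to u}F_{vu},\qquad I_v=\sum_{u:\,u\to v}F_{uv}.$$

Consider the field $Z(y)=\|y-c\|^{-2d}(c-y)$. By Euler's identity for homogeneous functions, $\operatorname{div}Z=d\,\|y-c\|^{-2d}$ almost everywhere. Its flux at infinity vanishes.

On a facet of $C_v$ we have $\langle n,y\rangle=0$, so $\langle Z,n\rangle=\langle c,n\rangle\|y-c\|^{-2d}$. On facets in $\partial\Sigma$ this is nonpositive, because $c\in\Sigma$. The divergence theorem therefore gives
$$O_v-I_v\ge dM_v. \tag{7}$$

On every facet, $|\langle c,n\rangle|=|\langle c-y,n\rangle|\le\|n\|_*\|y-c\|$. So Lemma 5(c) gives
$$O_v+I_v\le2dLM_v. \tag{8}$$
Combining (7) and (8),
$$I_v\le\frac{1-1/(2L)}{1+1/(2L)}\,O_v\le e^{-1/L}O_v. \tag{9}$$

We may assume that the starting vertex $v_0$ is far. For far $v$, let $\pi_j(v)$ be the probability that $T>j$ and the walk is at $v$ after $j$ steps. We claim that
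$$\pi_j(v)\le e^{-j/L}\,\frac{O_v}{O_{v_0}}. \tag{10}$$
This holds for $j=0$. If it holds for $j$, then by (9),
$$\pi_{j+1}(v)=\sum_{u\text{ far},\ u\to v}\pi_j(u)\frac{F_{uv}}{O_u}\le e^{-j/L}\frac{I_v}{O_{v_0}}\le e^{-(j+1)/L}\frac{O_v}{O_{v_0}} .$$

By (8),
$$\sum_{v\text{ far}}O_v\le2dL\int_{\|x\|\ge\varepsilon}\|x\|^{-2d}\,dx=2dL\,|K|\,\varepsilon^{-d}.$$
Since $\|y-c\|\le2$ on $K$, inequalities (7) and (4) give
$$O_{v_0}\ge dM_{v_0}\ge d\,4^{-d}(L+1)^{-d}|K|.$$
Summing (10) over the far vertices proves the lemma. ∎

When $H\ge1$, it follows that
$$\mathbb ET\le1+\int_0^\infty\min(1,He^{-t/L})\,dt=1+L+L\ln H. \tag{11}$$

### 4.3 Fixing a facet

For $y\in C_v$, write $y=\sum_{i\in B_v}\lambda_i(y)a_i$, and put $\lambda_i(y)=0$ for $i\notin B_v$. By complementary slackness, $\lambda(y)$ is the unique optimal dual solution for the objective $y$. So it is well defined on $\Sigma$.

On each cone, $\lambda_i$ agrees with a linear functional whose absolute value is at most $\kappa$ on every row, and hence on $K$. Splitting a segment in the convex set $\Sigma$ among the cones gives
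$$|\lambda_i(y)-\lambda_i(y')|\le\kappa\|y-y'\|\qquad(y,y'\in\Sigma). \tag{12}$$

Take $\varepsilon=1/(2L)$. Then $H\le(4L)^{2d+1}$. Since $L\ge d\ge2$, inequality (11) gives
$$\mathbb ET\le(2d+2)L\ln(4L)\le3\kappa d^2\ln(4\kappa d).$$

At the near vertex $v$ that the rule reaches, choose $y\in C_v$ with $\|y-c\|<\varepsilon$. Then $\sum_{i\in B_v}\lambda_i(y)\ge\|y\|>1/2$. So some $i\in B_v$ has
$$\lambda_i(y)>\frac1{2d}=\kappa\varepsilon .$$
By (12), $\lambda_i(c)>0$. Row $i$ is therefore tight both at $v$ and at every optimal solution.

Restrict to this facet and start a new phase. The other rows and the objective are replaced by their images in $\mathbb R^d/\mathbb Ra_i$. The new system is nondegenerate, and its feasible bases are the sets $B_u\setminus\{i\}$ with $i\in B_u$. Its tableau entries are among the old ones, so $\kappa$ does not increase.

Stop when the objective becomes zero. In dimension one, at most one step is needed. The expected total number of steps is at most
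$$\sum_{k=1}^d3\kappa k^2\ln(4\kappa d)\le2\kappa d^3\ln(4\kappa d).$$
In particular, a path of at most this length exists.

For the last assertion, let $A$ be TU and let the original objective $c_0$ be integral. Then $\lambda(c_0)$ is integral. Also $\|c_0\|\le d\|c_0\|_1$, because the inverse of a basis has entries in $\{0,\pm1\}$. So every positive coordinate of $\lambda(c)$, where $c=c_0/\|c_0\|$, is at least
$$\varepsilon:=\frac1{d\|c_0\|_1}.$$
For this $\varepsilon$, inequality (12) shows that $B_v$ contains the support of $\lambda(c)$ whenever $v$ is near. Every near vertex is therefore optimal. One phase suffices, and (11) gives the bound $O(d^2\log(2d\|c_0\|_1))$. ∎

### 4.4 Implementation

For rational data and a given upper bound on $\kappa$, the rule can be run in expected time polynomial in the input size and that bound. The bound on the number of pivots grows by only a constant factor.

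To see this, write $c=\sum_{i\in B_v}\gamma_ia_i$. The improving edges are those that release a row $i$ with $\gamma_i<0$. For such $i$, consider the $2d$-dimensional polytope
$$Q_i=\Bigl\{(\mu,s)\in\mathbb R_{\ge0}^{B_v\setminus\{i\}}\times\mathbb R_{\ge0}^{d+1}:\ \sum_j\mu_ja_j-\Bigl(\sum_ks_k\Bigr)c\in K\Bigr\}.$$
Integrate over $t=\sum_k s_k$, which has density $t^d/d!$, and substitute $\mu=t\mu'$. This gives
$$F_{vu}=2d\cdot d!\,|\det A_{B_v}|\,|\gamma_i|\operatorname{vol}(Q_i).$$

Each $Q_i$ is a projection of a rational polyhedron of polynomial size. Its volume therefore has a fully polynomial randomized approximation scheme [9].

Put $N=\lceil L\ln(4H)\rceil$, and sample each improving pivot within total variation distance $1/(4N)$ of the exact rule. By Lemma 8, from any vertex the phase ends within $N$ steps with probability at least $1/2$. Its expected length is thus at most $2N$. Testing nearness and finding $y$ is a linear program that does not involve $b$.

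## 5. Proof of Theorem 4

Suppose first that $\kappa_0<2$. Take the $d$-dimensional permutohedron, with facet inequalities $\sum_{i\in I}x_i\ge\binom{|I|+1}2$. Each edge vector has the form $e_i-e_j$. It changes the released constraint by exactly $1$ and every other constraint by at most $1$, so $\kappa=1$. The diameter is the largest number of inversions of a permutation, $\binom{d+1}2\ge\kappa_0d^2/14$.

Now let $k=\lfloor\kappa_0\rfloor\ge2$.

**The fan.** Write $s(z)=z_1+\dots+z_d$. For $0\le i<j\le d-1$ and $0\le\ell\le k$, define
$$f_{ij\ell}(z)=z_{i+1}+\dots+z_j-\frac\ell k\,s(z).$$
All coefficients of these functionals lie in $[-1,1]$.

On the simplex $\{z\ge0:s(z)=k\}$, use the coordinates $t_j=z_1+\dots+z_j$ for $1\le j\le d-1$, and put $t_0=0$. The hyperplanes $f_{ij\ell}=0$ become $t_j-t_i=\ell$. They cut out the standard Freudenthal triangulation.

Each cell of this triangulation is specified by the integer parts of the $t_j$ and the order of their fractional parts. Its vertices are integral. Its barycentric coordinates are the gaps between $0$, the ordered fractional parts, and $1$, so they have the form $\pm f_{ij\ell}$.

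Take the cones over these cells, together with their images under all coordinate sign changes. This is a complete simplicial fan.

**The polytope.** Put
$$q(z)=Ms(z)+\sum_{i<j}\sum_{\ell=1}^{k-1}|f_{ij\ell}(z)| .$$
For large $M$, the function $q$ is convex and strictly increasing in each coordinate. Hence $y\mapsto q(|y_1|,\dots,|y_d|)$ is convex, and its maximal domains of linearity are exactly our cones. It is therefore the support function of a simple polytope with this normal fan.

Scale the facet normals to be the vertices of the cells, with their signs. They all have $\ell_1$-norm $k$. The coordinate functionals of each feasible basis are among the $\pm f_{ij\ell}$, up to coordinate sign changes. Thus $\kappa\le k$.

**The diameter.** Label each vertex by the signs of $f_{ij\ell}(|y_1|,\dots,|y_d|)$ for $1\le\ell\le k-1$, where $y$ is interior to its normal cone. Crossing a wall inside an orthant changes one sign. Crossing a coordinate hyperplane changes none.

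Let $p=\lfloor d/2\rfloor$. If $i<p\le j$ and $1\le\ell\le k-1$, then $f_{ij\ell}(e_d)<0<f_{ij\ell}(e_p)$. There are $p(d-p)$ such pairs $(i,j)$. So a vertex whose normal cone contains $e_d$ and a vertex whose normal cone contains $e_p$ are at distance at least
$$(k-1)\,p(d-p)\ge\frac{\kappa_0}3\cdot\frac{2d^2}9\ge\frac{\kappa_0d^2}{14}.\qquad∎$$

## 6. What remains open

Balinski's polyhedra are unbounded, and the polytopes of Theorem 4 are not TU in general. So these results do not decide whether *bounded* TU polytopes have subquadratic diameter. Joint sharpness in both parameters is proved for $\kappa$, but not for $\Delta$. For increasing paths on TU polyhedra with arbitrary objectives, the worst case lies between $\Omega(d^2)$ and $O(d^3\log d)$.

## References

1. M. L. Balinski, The Hirsch conjecture for dual transportation polyhedra, *Math. Oper. Res.* 9 (1984).
2. M. Bludov, D. Gribanov, M. Klimenko, A. Kupavskii, Z. Lángi, A. Rogozin, V. Voronov, On the vertices of Delta-modular polyhedra, arXiv:2506.12774.
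3. N. Bonifas, M. Di Summa, F. Eisenbrand, N. Hähnle, M. Niemeier, On sub-determinants and the diameter of polyhedra, *Discrete Comput. Geom.* 52 (2014); arXiv:1108.4272.
4. S. Borgwardt, E. Finhold, R. Hemmecke, On the circuit diameter of dual transportation polyhedra, arXiv:1405.3184.
5. T. Brunsch, A. Großwendt, H. Röglin, Solving totally unimodular LPs with the shadow vertex algorithm, *STACS* 2015.
6. Y. Chen, A. Wiebe, Non-realizability of 4091 topological prismatoids, arXiv:2611.38348.
7. D. Dadush, N. Hähnle, On the shadow simplex method for curved polyhedra, *Discrete Comput. Geom.* 56 (2016); arXiv:1412.6705.
8. M. Dyer, A. Frieze, Random walks, totally unimodular matrices, and a randomised dual simplex algorithm, *Math. Program.* 64 (1994).
9. M. Dyer, A. Frieze, R. Kannan, A random polynomial-time algorithm for approximating the volume of convex bodies, *J. ACM* 38 (1991).
10. F. Eisenbrand, S. Vempala, Geometric random edge, *Math. Program.* 164 (2017).
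11. A. Figalli, F. Maggi, A. Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, *Invent. Math.* 182 (2010).
12. M. S. Floater, A. Gillette, N. Sukumar, Gradient bounds for Wachspress coordinates on polytopes, *SIAM J. Numer. Anal.* 52 (2014); arXiv:1306.4385.
13. T. Ju, S. Schaefer, J. Warren, M. Desbrun, A geometric construction of coordinates for convex polyhedra using polar duals, *Symposium on Geometry Processing* 2005.
14. T. Kitahara, S. Mizuno, A bound for the number of different basic solutions generated by the simplex method, *Math. Program.* 137 (2013).
15. J. B. Orlin, A polynomial time primal network simplex algorithm for minimum cost flows, *Math. Program.* 78 (1997).
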